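\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The critical H\"older exponent for weak well-posedness of interactive super-Brownian motion}
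\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider super-Brownian motion whose spatial motion and branching rate depend on the current population. For bounded nondegenerate coefficients and a branching rate common to all locations, we prove existence and uniqueness in law when the coefficients are H\"older continuous of order greater than $1/2$ in the bounded Lipschitz metric. In every dimension $d\ge2$ this exponent is optimal: below $1/2$, uniqueness in law fails even for Brownian motion and a branching rate arbitrarily close to one. If the rate also depends on location and $d\ge3$, uniqueness fails for every exponent below $d/(d+2)$. The positive result combines a comparison of synchronized lookdown systems with a concave power entropy that absorbs the singular error terms. The counterexamples use the small-scale clustering of the population to pass a signal from infinitesimal to macroscopic scales.
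\end{abstract}

\section{Introduction}

In an interactive branching population, the motion and reproduction of an individual depend on the configuration of the whole population. M\'el\'eard and Roelly \cite{MR} constructed the diffusion limits of such models for continuous coefficients. Interaction destroys the branching property, and with it the log-Laplace equation. Uniqueness in law for their martingale problem has therefore been a long-standing question; see \cite[Section~V.5]{P02} and the discussion in \cite{WYZ}.

In finite dimensions, very little regularity is needed. Continuity of a nondegenerate diffusion matrix suffices by the theorem of Stroock and Varadhan \cite{SV}, and Athreya et al.\ \cite{ABBP} proved a counterpart for branching diffusions with finitely many sites. Bass and Perkins \cite{BP} obtained uniqueness for a class of super-Markov chains on a countable space with H\"older continuous, population-dependent branching rates.

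On $\R^d$, uniqueness for interactive motion was proved under Lipschitz conditions by Perkins \cite{P95} and by Donnelly and Kurtz \cite{DK99}; see also \cite[Theorem~V.5.1]{P02}. A time change extends this to Lipschitz branching rates that depend on the population but not on the location. These arguments go through a strong equation and a Gronwall estimate. They need no ellipticity, but they do not reach H\"older coefficients.

For general interactive branching, Perkins \cite[Section~V.5]{P02} recorded uniqueness in law as open. Dawson and March \cite{DM} treated Fleming--Viot processes with nearly constant sampling rates. On the line, Ji, Xiong and Yang \cite{JXY} treated rates that are constant on the intervals of a finite partition, and Li, Xiong and Yang \cite{LXY} recently studied rates depending on the local density. We know of no earlier result on $\R^d$ for general coefficients that are only H\"older in the measure, and of no earlier example of nonuniqueness in law with continuous nondegenerate coefficients.

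We study the following martingale problem. For $\phi\in C_b^2(\R^d)$, the process
\begin{equation}\label{eq:mp1}
 M_t(\phi)=X_t(\phi)-X_0(\phi)-\int_0^tX_s(A_{X_s}\phi)\dd s,
 \qquad
 A_\mu\phi=\tfrac12\operatorname{tr}\bigl(a(\mu,\cdot)\nabla^2\phi\bigr)+b(\mu,\cdot)\cdot\nabla\phi,
\end{equation}
is a continuous local martingale with
\begin{equation}\label{eq:mp2}
 \langle M(\phi)\rangle_t=\int_0^tX_s\bigl(\gamma(X_s,\cdot)\phi^2\bigr)\dd s .
\end{equation}
We show that, when $\gamma$ does not depend on the location and $d\ge2$, the critical H\"older exponent for uniqueness in law is $1/2$.

A count in Hellinger distance explains this value, although the proofs do not rely on it. On the time scale $1/n$ the population consists of about $n$ families of diameter $n^{-1/2}$. Multiplying the diffusivity by $1+\eta$ moves the joint law of their displacements by a Hellinger distance of order $\eta\sqrt n$, and moves the measure by $\eta/\sqrt n$. The smallest detectable change is thus $\eta=n^{-1/2}$, and it corresponds to a distance $1/n$ between measures. An $\alpha$-H\"older coefficient responds by at most $n^{-\alpha}$, so it can amplify the change only if $\alpha<1/2$.

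The uniqueness proof has four stages. First, a time change reduces the problem to a Fleming--Viot process, which we approximate by a lookdown system with $N$ levels. Second, we compare two copies of this system that differ on one dyadic block of levels. Third, a concave power entropy turns this comparison into a gradient bound uniform in $N$. Fourth, we let the approximating system follow an arbitrary solution by means of a small drift, whose effect is controlled by the gradient bound.

The scheme has a parallel in the work of Xiong and Xu \cite{XX} on cyclic catalytic SPDEs. They compare synchronized solutions through the difference of square roots, and remove the resulting singular error with the occupation estimate produced by a concave power. Their Hellinger functional acts on densities, which do not exist here for $d\ge2$. We use instead the square roots of the diffusion matrices on each block of levels, and apply the concave power to the distance between the two copies. Several tools are borrowed. The lookdown system is that of Donnelly and Kurtz \cite{DK96}, and conditioning on the total mass is due to Perkins \cite{P92}. Reflection coupling is due to Lindvall and Rogers \cite{LR}, and the concave comparison function has a well-known analogue in Ishii and Lions \cite{IL}. The tracking drift comes from Kulik and Scheutzow \cite{KS}, who met the exponent $1/2$ for delay equations. They remove the drift by Girsanov's theorem, at a cost that would diverge here with the number of particles. Nonuniqueness caused by infinitely many scales is familiar from Nadirashvili's example \cite{N}, where the coefficients are discontinuous.

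There are three main theorems. Theorem~\ref{thm:unique} lowers the Lipschitz condition to any H\"older exponent above $1/2$, under ellipticity. Theorem~\ref{thm:half} shows that this is optimal. In particular, the uniqueness question for continuous nondegenerate branching rates has a negative answer, and the results of \cite{SV,BP} have no analogue on $\R^d$ for $d\ge2$. Theorem~\ref{thm:local} shows that, for location-dependent rates, no H\"older exponent below one suffices in all dimensions. We do not decide the endpoint $\alpha=1/2$ or the optimal exponent for $d=1$, and we prove no uniqueness result for location-dependent rates.

Section~\ref{sec:prelim} states the results. Section~\ref{sec:approx} introduces the lookdown approximations, and Section~\ref{sec:apriori} proves the gradient bound. Section~\ref{sec:stab} proves uniqueness. Section~\ref{sec:non} constructs the counterexamples. The appendix contains a standard compactness lemma.

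\section{Preliminaries and main results}\label{sec:prelim}

Let $\cM$ be the space of finite measures on $\R^d$, and let $\cP\subset\cM$ be the probability measures. Write $\mu(\phi)=\int\phi\dd\mu$. The weak topology on $\cM$ is induced by the bounded Lipschitz metric
\[
 \rho(\mu,\nu)=\sup\bigl\{|\mu(\phi)-\nu(\phi)|:\ \|\phi\|_\infty\le1,\ \operatorname{Lip}(\phi)\le1\bigr\}.
\]
Matrices carry the Hilbert--Schmidt norm, and $\rho(\mu,\emptyset)=\infty$.

\begin{assumption}\label{ass}
Let $\alpha\in(0,1]$. The coefficients $a,b,\gamma$ are defined on $\cM\times\R^d$, and $a$ is symmetric. There are $c_0,C_0>0$ such that $a\ge c_0I$, $\gamma\ge c_0$, and each $f\in\{a,b,\gamma\}$ satisfies
\[
 |f|\le C_0,\qquad |f(\mu,x)-f(\nu,y)|\le C_0\bigl(\rho(\mu,\nu)^\alpha+|x-y|^\alpha\bigr).
\]
\end{assumption}

\begin{definition}
A solution with initial state $X_0\in\cM$ is a continuous adapted $\cM$-valued process satisfying \eqref{eq:mp1}--\eqref{eq:mp2} for all $\phi\in C_b^2(\R^d)$. Uniqueness in law means that all such solutions have the same law on $C([0,\infty);\cM)$.
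\end{definition}

\begin{theorem}[Weak well-posedness above $1/2$]\label{thm:unique}
Let $d\ge1$. Suppose that Assumption~\ref{ass} holds with $\alpha>1/2$ and that $\gamma(\mu,x)=\gamma(\mu)$. Then, for every $X_0\in\cM$, the problem \eqref{eq:mp1}--\eqref{eq:mp2} has a solution, and the solution is unique in law.
\end{theorem}

In the next two theorems, $a=I$, $b=0$, $0<\delta\le1/2$, and $X_0$ is any probability measure with a density in $C_c^\infty(\R^d)$.

\begin{theorem}[Nonuniqueness below $1/2$]\label{thm:half}
Let $d\ge2$ and $0<\alpha<1/2$. There is $\theta:\cM\to[0,\delta]$ with $|\theta(\mu)-\theta(\nu)|\le\rho(\mu,\nu)^\alpha$ such that uniqueness in law from $X_0$ fails for $\gamma(\mu)=1+\theta(\mu)$.
\end{theorem}

\begin{theorem}[Location-dependent rates]\label{thm:local}
Let $d\ge3$ and $0<\alpha<d/(d+2)$. There are $\psi\in C_c^\infty(\R^d)$ with $|\psi|\le1$ and $\theta:\cM\to[0,\delta]$ with $|\theta(\mu)-\theta(\nu)|\le\rho(\mu,\nu)^\alpha$ such that uniqueness in law from $X_0$ fails for $\gamma(\mu,x)=1+\theta(\mu)\psi(x)$.
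\end{theorem}

\section{Lookdown approximations}\label{sec:approx}

In Sections~\ref{sec:approx}--\ref{sec:stab} we assume $1/2<\alpha<1$. This loses nothing, because the coefficients are bounded.

We first remove the total mass. Call functions $\hat a,\hat b$ on $[0,\infty)\times\cP\times\R^d$ \emph{admissible} if they are jointly continuous and satisfy the conditions on $a,b$ in Assumption~\ref{ass}, uniformly on bounded time intervals. Let $\hat A_{t,\pi}$ be the corresponding operator. A continuous $\cP$-valued process $\pi$ solves the \emph{Fleming--Viot problem} if, for all $\phi\in C_b^2$,
\begin{equation}\label{eq:fv}
 \hat M_t(\phi)=\pi_t(\phi)-\pi_0(\phi)-\int_0^t\pi_s(\hat A_{s,\pi_s}\phi)\dd s
\end{equation}
is a martingale with bracket $\int_0^t(\pi_s(\phi^2)-\pi_s(\phi)^2)\dd s$.

\begin{proposition}[Reduction]\label{prop:reduce}
If uniqueness in law holds for every Fleming--Viot problem with admissible coefficients, then it holds in Theorem~\ref{thm:unique}.
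\end{proposition}

\begin{proof}
The total mass $Z_t=X_t(1)$ is a nonnegative local martingale, so it stays at zero after its first zero $\zeta\le\infty$. We may assume $Z_0>0$. For $t<\zeta$ put $H_t=\int_0^t\gamma(X_s)Z_s^{-1}\dd s$. Then $\log Z+H/2$ is a local martingale on $[0,\zeta)$ with bracket $H$. On $\{H_{\zeta-}<\infty\}$, the process $\log Z$ has a finite limit at $\zeta$. This forces $\zeta=\infty$ and then $H_\infty=\infty$. Hence $H_{\zeta-}=\infty$ almost surely.

Let $\tau$ be the inverse of $H$, and put $z_s=Z_{\tau_s}$ and $\pi_s=X_{\tau_s}/z_s$. Then $z_s=Z_0\exp(W_s-s/2)$ for a Brownian motion $W$ in the time-changed filtration $(\mathcal G_s)$. It\^o's formula gives, before $\zeta$,
\[
 \mathrm d\frac{X_t(\phi)}{Z_t}=\frac{X_t(A_{X_t}\phi)}{Z_t}\dd t
 +\frac1{Z_t}\Bigl(\mathrm dM_t(\phi)-\frac{X_t(\phi)}{Z_t}\dd M_t(1)\Bigr).
\]
Since $\gamma$ does not depend on the location, the martingale part is orthogonal to $M(1)$. Thus $\pi$ satisfies \eqref{eq:fv}, with the required bracket, with $\langle\hat M(\phi),W\rangle=0$, and with
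\begin{equation}\label{eq:hat}
 (\hat a,\hat b)(s,\pi,x)=\frac{z_s}{\gamma(z_s\pi)}\,(a,b)(z_s\pi,x).
\end{equation}
These coefficients are admissible for each fixed path $z$.

Let $L$ be $\hat M(\phi)$ or $\hat M(\phi)^2-\langle\hat M(\phi)\rangle$. Both are square-integrable martingales orthogonal to $W$. A bounded $\sigma(W)$-measurable variable $\Phi$ is a constant plus a stochastic integral against $W$. Hence $\E[\Phi\mathbf 1_B(L_t-L_s)]=0$ for $s<t$ and $B\in\mathcal G_s$. Use countably many $\phi,s,t,B$ and then approximate. It follows that, almost surely, the conditional law of $\pi$ given $W$ solves the Fleming--Viot problem with coefficients \eqref{eq:hat}. By hypothesis, the law of $(z,\pi)$ is determined. So is that of $X$, because $\tau_s=\int_0^sz_r\gamma(z_r\pi_r)^{-1}\dd r$, $X_{\tau_s}=z_s\pi_s$, and $X=0$ after $\tau_\infty$.
\end{proof}

Fix admissible coefficients and $T>0$, and freeze the coefficients in time after $T$. Let $c_0$ be their ellipticity constant, and set
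\[
 \sigma_0=\sqrt{c_0/2},\qquad \hat\sigma=(\hat a-\sigma_0^2I)^{1/2}.
\]
The square root is Lipschitz on $\{S:S\ge\sigma_0^2I\}$, so $\hat\sigma$ is bounded and $\alpha$-H\"older. Fix also $m\ge1$, $F\in C_c^\infty((\R^d)^m)$ and $\chi\in C_c((0,T))$. Until the end of Section~\ref{sec:stab}, constants may depend on these data and on $\alpha$. They never depend on the number of levels $N$, the block index $k$, or the parameters $h,h_0,\lambda$ introduced below.

Let $N=2^{\bar k+1}-1\ge m$. Split the levels $1,\dots,N$ into the blocks $I_k=\{2^k,\dots,2^{k+1}-1\}$, $0\le k\le\bar k$. For $v\in(\R^d)^N$ and $f\in[0,\infty)^N$, define
\[
 |v|_k^2=2^{-k}\sum_{j\in I_k}|v_j|^2,\qquad \|f\|=\max_k\,2^{-k}\sum_{j\in I_k}f_j .
\]
Let $\mathsf m(x)=N^{-1}\sum_j\delta_{x_j}$. Convolve the functions $x\mapsto\hat\sigma(t,\mathsf m(x),x_j)$ and $x\mapsto\hat b(t,\mathsf m(x),x_j)$ with a smooth probability density supported in $\{\max_j|x_j|\le1/N\}$. Call the results $\sigma_j(t,x)$ and $b_j(t,x)$. They differ from the original functions by at most $CN^{-\alpha}$.

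We have $\rho(\mathsf m(x),\mathsf m(y))^2\le N^{-1}\sum_j|x_j-y_j|^2$. Hence, for random configurations $x,y$ with $e_j=\E|x_j-y_j|^2$, Jensen's inequality gives
\begin{equation}\label{eq:coef}
 \Bigl\|\Bigl(\E\bigl[|\sigma_j(t,x)-\sigma_j(t,y)|^2+|b_j(t,x)-b_j(t,y)|^2\bigr]\Bigr)_{j\le N}\Bigr\|\le C\|e\|^\alpha .
\end{equation}

The approximating system is
\begin{equation}\label{eq:ld}
 \mathrm dx_j=b_j(t,x)\dd t+\sigma_0\dd B_j+\sigma_j(t,x)\dd B_j'+\sum_{i<j}(x_i-x_j)(t-)\dd\Pi_{ij}.
\end{equation}
Here $B_j,B_j'$ are $d$-dimensional Brownian motions, $\Pi_{ij}$ are Poisson processes of rate one, and all are independent. At a jump of $\Pi_{ij}$, level $j$ copies level $i$. We denote this linear map by $\Gamma_{ij}$. Regard $F$ as a function of the first $m$ levels, and put
\begin{equation}\label{eq:u}
 u(t,x)=u^N(t,x)=\E_{t,x}\int_t^\infty\chi(s)F(x(s))\dd s .
\end{equation}
For fixed $N$ the coefficients have bounded spatial derivatives of every order, and the jumps are linear. By differentiability of the flow, $u$ is a $C^{1,2}$ solution of the backward equation with bounded spatial derivatives. Moreover, $|u|\le C$, and $u=0$ for $t\ge T$.

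The next lemma describes how copying propagates second moments.

\begin{lemma}[Ancestral semigroup]\label{lem:anc}
Let $\lambda\ge0$. Suppose that $e_j,f_j\ge0$, that the $e_j$ are absolutely continuous, and that
\begin{equation}\label{eq:ode}
 e_j'\le\sum_{i<j}(e_i-e_j)-\lambda e_j+f_j,\qquad j\le N .
\end{equation}
Then
\begin{equation}\label{eq:anc}
 \|e(s)\|\le3\|e(0)\|+3\int_0^s\mathrm e^{-\lambda(s-r)}\|f(r)\|\dd r .
\end{equation}
If $e(0)$ is supported in $I_k$ and $n=2^k\ge2$, the first term can be replaced by $C\mathrm e^{-ns/4}\|e(0)\|$.
\end{lemma}

\begin{proof}
Let $p_s$ be the semigroup of the chain that jumps from $j$ to each $i<j$ at rate one. From any level at least $i$, the chain jumps below $i$ at rate $i-1$. Therefore
\[
 (p_sf)_j=\mathrm e^{-(j-1)s}f_j+\sum_{i<j}q_if_i,\qquad q_i=(1-\mathrm e^{-s})\mathrm e^{-(i-1)s}.
\]
For $s>0$ the weights $q_i$, $i\ge1$, are decreasing with sum one. Also $\sum_{i\le l}f_i\le2l\|f\|$ for every $l$. Summation by parts gives $\sum_iq_if_i\le2\|f\|$, so $\|p_sf\|\le3\|f\|$. If $f$ is supported in $I_k$, the same formula gives
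\[
 \|p_sf\|\le(1+ns)\mathrm e^{-(n-1)s}\|f\|\le C\mathrm e^{-ns/4}\|f\|.
\]
Both claims follow by variation of constants, since $p_s$ preserves positivity.
\end{proof}

\section{Uniform a priori estimates}\label{sec:apriori}

Call $\Theta\in(\R^d)^N$ a \emph{$k$-direction} if it is supported in $I_k$ and $|\Theta|_k=1$. With suprema over $t\ge0$, $x$, and $k$-directions $\Theta$, define
\[
 \omega_k(h)=\sup|u(t,x+h\Theta)-u(t,x)|,\qquad
 G_k=\sup|\Theta\cdot\nabla u(t,x)|,\qquad G=\sum_kG_k .
\]
For fixed $N$, $G$ is finite and $\omega_k$ is Lipschitz. Furthermore,
\begin{equation}\label{eq:lip}
 |v\cdot\nabla u|\le\sum_lG_l|v|_l,\qquad
 |u(t,x+v)-u(t,x)|\le\sum_lG_l|v|_l .
\end{equation}
Our aim is to bound $G$ independently of $N$.

In the next two lemmas, $n=2^k$. The processes $x(s),y(s)$ are copies of \eqref{eq:ld} started at time $t$ from $x$ and $x+h\Theta$, and $s$ is the time elapsed since $t$. We write $e_j(s)=\E|y_j(s)-x_j(s)|^2$. For any coupling, the Markov property of each copy gives
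\begin{equation}\label{eq:dpp}
 |u(t,x+h\Theta)-u(t,x)|\le\E\bigl|u(t+s,y(s))-u(t+s,x(s))\bigr|+Cs\sup_{r\le s}\|e(r)\|^{1/2}.
\end{equation}

A perturbation of the block $I_k$ is forgotten after a time of order $1/n$. This controls $\omega_k(h)$ for $h$ slightly below $1/n$.

\begin{lemma}[Synchronized copies]\label{lem:sync}
Let $\eps=(2\alpha-1)/4$. There is $k_1$, independent of $N$, such that for $k\ge k_1$,
\[
 \omega_k(h)\le C(G+1)n^{-\eps}h,\qquad n^{-1-\eps}\le h\le2n^{-1-\eps}.
\]
\end{lemma}

\begin{proof}
Drive both copies by the same noises, and put $s_0=n^{-1+\eps}$. By It\^o's formula and \eqref{eq:coef}, the vector $e$ satisfies \eqref{eq:ode} with $\lambda=0$ and $\|f\|\le\|e\|+C\|e\|^\alpha$. Initially $e$ is supported in $I_k$ and $\|e(0)\|=h^2$. By the choice of $\eps$,
\[
 s_0h^{2\alpha-2}\le n^{-(2\alpha-1)+\eps(3-2\alpha)}\le n^{-2\eps}.
\]
As long as $\|e\|\le4h^2$ and $s\le s_0$, we have $\|f\|\le Ch^{2\alpha}$, and \eqref{eq:anc} gives $\|e(s)\|\le(3+Cn^{-2\eps})h^2$. For large $n$, continuity shows that $\|e\|\le4h^2$ on all of $[0,s_0]$. The last assertion of Lemma~\ref{lem:anc} now yields
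\[
 \|e(s_0)\|\le Ch^2\bigl(\mathrm e^{-n^\eps/4}+n^{-2\eps}\bigr)\le Ch^2n^{-2\eps}.
\]
By \eqref{eq:lip}, the first term on the right of \eqref{eq:dpp} is at most $G\|e(s_0)\|^{1/2}$. The second is at most $Cs_0h\le Cn^{-\eps}h$.
\end{proof}

For smaller $h$ we keep all noises synchronized except in one direction. Let $\beta$ be the value at time one of a Brownian motion started at $1$ and stopped on leaving $(0,2)$. Then $\E\beta=1$, and strict convexity gives
\begin{equation}\label{eq:calpha}
 c_\alpha:=\E\beta^{1+\alpha}-1>0 .
\end{equation}

\begin{lemma}[Reflection in one direction]\label{lem:refl}
There is $c_1\in(0,1]$ such that, for every $k$ and $0<h\le c_1/n$,
\[
 \omega_k(h)\le\E\,\omega_k(h\beta)+C(G+1)n^\alpha h^{1+\alpha}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the coupling.}
The vector $\hat\Theta=\Theta/\sqrt n$ has Euclidean length one. Measure $B=(B_j)_j$ from the starting time. Let $r_s$ be the process $h-2\sigma_0n^{-1/2}\hat\Theta\cdot B_s$, stopped at its exit time $\tau$ from $(0,2h)$. Drive $y$ by the same $B'$ and $\Pi$ as $x$, but replace $B$ by the Brownian motion
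\[
 \tilde B_s=B_s-2\hat\Theta\,(\hat\Theta\cdot B_{s\wedge\tau}).
\]
Then $\sigma_0(\tilde B-B)=(r-h)\Theta$. At time $s_0=nh^2/(4\sigma_0^2)$, the variable $r_{s_0}$ has the law of $h\beta$.

Write $y-x=r\Theta+v$, so that $v(0)=0$. Between jumps,
\[
 \mathrm dv_j=\bigl(b_j(y)-b_j(x)\bigr)\dd s+\bigl(\sigma_j(y)-\sigma_j(x)\bigr)\dd B_j'.
\]
At a jump of $\Pi_{ij}$, the coordinate $v_j$ becomes $v_i+r(\Theta_i-\Theta_j)$.

\emph{Step 2: the remainder.}
Put $w_j=\E|v_j|^2$, so that $\|e\|\le2\|w\|+8h^2$. If neither $i$ nor $j$ belongs to $I_k$, the jump is an ordinary copy. Otherwise $i<2n$, and the new value of $|v_j|^2$ exceeds $|v_i|^2$ by at most
\[
 |v_i|^2+16h^2\bigl(|\Theta_i|^2+|\Theta_j|^2\bigr).
\]
Summed over these $i$, the expected excess is at most $2n\|w\|+16nh^2+32nh^2|\Theta_j|^2$. Together with \eqref{eq:coef}, this shows that $w$ satisfies \eqref{eq:ode} with $\lambda=0$ and
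\[
 \|f\|\le Cn\bigl(\|w\|+h^2\bigr)+C\bigl(\|w\|+h^2\bigr)^\alpha .
\]
Suppose $nh\le1$. As long as $\|w\|\le h^2$ and $s\le s_0$, inequality \eqref{eq:anc} gives
\begin{equation}\label{eq:w}
 \|w(s)\|\le Cnh^2\bigl(nh^2+h^{2\alpha}\bigr)\le C_1h^2(nh)^{2\alpha},
\end{equation}
where we used $n\le n^{2\alpha}$. Choose $c_1$ with $C_1c_1^{2\alpha}<1$. By continuity, \eqref{eq:w} then holds on all of $[0,s_0]$.

\emph{Step 3: conclusion.}
Insert the point $x(s_0)+r_{s_0}\Theta$ between $x(s_0)$ and $y(s_0)$. By \eqref{eq:lip}, the first term on the right of \eqref{eq:dpp} is at most $\E\omega_k(h\beta)+G\|w(s_0)\|^{1/2}$. The second is at most $Cnh^3\le Ch(nh)^\alpha$. Apply \eqref{eq:w} and take the supremum over $t,x,\Theta$.
\end{proof}

The error in Lemma~\ref{lem:refl} is absorbed by a concave power.

\begin{lemma}[Power entropy]\label{lem:entropy}
Let $\omega$ be continuous on $[0,2h_0]$ with $\omega(0)=0$, and let $D,D'>0$. Suppose that
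\[
 \omega(h)\le\E\,\omega(h\beta)+Dh^{1+\alpha}\quad(0<h\le h_0),\qquad
 \omega(h)\le D'h\quad(h_0\le h\le2h_0).
\]
Then $\omega(h)\le C(Dh_0^\alpha+D')h$ on $[0,2h_0]$, with $C$ depending only on $\alpha$.
\end{lemma}

\begin{proof}
Set $\Phi(h)=h-h^{1+\alpha}/(4h_0^\alpha)$. Then $h/2\le\Phi(h)\le h$ on $[0,2h_0]$. By \eqref{eq:calpha},
\begin{equation}\label{eq:prod}
 \Phi(h)-\E\Phi(h\beta)=\frac{c_\alpha}{4h_0^\alpha}\,h^{1+\alpha},\qquad 0\le h\le h_0 .
\end{equation}
Take $L=2D'+5Dh_0^\alpha/c_\alpha$. Suppose that $\omega-L\Phi$ has a positive maximum. It is then attained at some $h\in(0,h_0)$. At this point, the first hypothesis and \eqref{eq:prod} give $(\omega-L\Phi)(h)<\E(\omega-L\Phi)(h\beta)$, which is impossible. Hence $\omega\le L\Phi$.
\end{proof}

\begin{remark}
By It\^o's formula, the left side of \eqref{eq:prod} is a constant multiple of $n^{-1}h_0^{-\alpha}\E\int_0^{s_0\wedge\tau}r_s^{\alpha-1}\dd s$. It is a singularly weighted occupation time near the diagonal, and it plays the part of the boundary occupation estimate in \cite{XX}.
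\end{remark}

\begin{proposition}[Uniform gradient bound]\label{prop:grad}
We have $\sup_NG<\infty$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:refl} and~\ref{lem:entropy}, followed by $h\downarrow0$, show that for every $h_0\le c_1/n$,
\begin{equation}\label{eq:Gk}
 G_k\le C(G+1)(nh_0)^\alpha+C\sup_{h_0\le h\le2h_0}\frac{\omega_k(h)}h .
\end{equation}
For large $k$, take $h_0=n^{-1-\eps}$ and use Lemma~\ref{lem:sync}. This gives $G_k\le C(G+1)2^{-\alpha\eps k}$. Hence there is $k_2$, independent of $N$, such that $\sum_{k\ge k_2}G_k\le(G+1)/4$.

For $k<k_2$, take $h_0=c/n$ and bound $\omega_k$ by $2\|u\|_\infty$. Choose $c\le c_1$ so small that the first terms in \eqref{eq:Gk} have sum at most $(G+1)/4$ over $k<k_2$. The second terms have sum at most a constant independent of $N$. Thus $G\le(G+1)/2+C$. Since $G$ is finite, the claim follows.
\end{proof}

\section{Stability and uniqueness in law}\label{sec:stab}

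To compare an arbitrary solution with \eqref{eq:ld}, we use a special case of the superposition principle of R\"ockner, Xie and Zhang \cite{RXZ}. Consider on $(\R^d)^N$ the operator
\begin{equation}\label{eq:Lbar}
 \bar L_tv=\sum_j\Bigl(\tfrac12\operatorname{tr}\bigl(\bar a_j(t,x)\nabla_j^2v\bigr)+\bar b_j(t,x)\cdot\nabla_jv\Bigr)
 +\sum_{i<j}\bigl(v\circ\Gamma_{ij}-v\bigr),
\end{equation}
with bounded Borel coefficients and $\bar a_j\ge c_0I$. Let $(\Lambda_t)$ be a weakly continuous family of probability measures such that $\Lambda_t(v)=\Lambda_0(v)+\int_0^t\Lambda_s(\bar L_sv)\dd s$ for all $v\in C_c^2$. Then the martingale problem for $\bar L$ has a solution with marginals $\Lambda_t$. The growth condition of \cite{RXZ} holds because the jumps have bounded rate and size at most $2|x|$. By the equivalence of martingale problems and stochastic equations \cite{K11}, this solution can be realized as a weak solution of \eqref{eq:ld} with coefficients $\bar b_j$ and $\bar\sigma_j=(\bar a_j-\sigma_0^2I)^{1/2}$.

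\begin{proposition}[Stability]\label{prop:stab}
Let $\pi$ solve the Fleming--Viot problem, with any initial distribution. Then
\[
 \int_0^T\chi(t)\,\E\pi_t^{\otimes m}(F)\dd t=\lim_{N\to\infty}\E\pi_0^{\otimes N}\bigl(u^N(0,\cdot)\bigr).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a particle system with the sampling marginals.}
Given $\pi_t$, let $\xi$ have law $\pi_t^{\otimes N}$, and let $\Lambda_t$ be the unconditional law of $\xi$. Define
\[
 (\bar a_j,\bar b_j)(t,x)=\E\bigl[(\hat a,\hat b)(t,\pi_t,\xi_j)\,\big|\,\xi=x\bigr],
\]
choosing jointly Borel versions with the same bounds as $\hat a,\hat b$. Apply It\^o's formula to $\prod_j\pi_t(\phi_j)$. For $v=\phi_1\otimes\dots\otimes\phi_N$, the bracket terms sum to $\sum_{i<j}\pi_t^{\otimes N}(v\circ\Gamma_{ij}-v)$. Taking expectations, and approximating functions in $C_c^2$ by sums of products, we see that $\Lambda$ solves the forward equation for \eqref{eq:Lbar}.

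Let $x(t)$ be the weak solution with marginals $\Lambda_t$ described above. By the conditional Jensen inequality and the Lipschitz property of the square root, for almost every $t$ and every $j$,
\begin{equation}\label{eq:err}
 \E\bigl[|\bar\sigma_j-\sigma_j|^2+|\bar b_j-b_j|^2\bigr](t,x(t))\le C\epsilon_N(t),
 \qquad \epsilon_N(t)=N^{-2\alpha}+\E\rho\bigl(\pi_t,\mathsf m(\xi)\bigr)^{2\alpha}.
\end{equation}
The law of large numbers for empirical measures and bounded convergence give $\bar\epsilon_N:=\int_0^T\epsilon_N(t)\dd t\to0$.

\emph{Step 2: a synchronized copy with a tracking drift.}
Fix $\lambda\ge1$. Let $y$ solve \eqref{eq:ld} with the noises of $x$, with $y(0)=x(0)$, and with the additional drift $\lambda(x_j-y_j)$ at level $j$. This equation has Lipschitz coefficients, so it has a strong solution. Put $e_j=\E|x_j-y_j|^2$.

The additional drift contributes $-2\lambda e_j$ to $e_j'$. The other drifts contribute at most $e_j$ plus their mean square difference. Hence $e$ satisfies \eqref{eq:ode} with this $\lambda$ and, by \eqref{eq:coef} and \eqref{eq:err}, with $\|f\|\le C(\|e\|^\alpha+\epsilon_N)$. The quantity $e_*=\sup_{t\le T}\|e(t)\|$ is finite, and \eqref{eq:anc} gives $e_*\le C\lambda^{-1}e_*^\alpha+C\bar\epsilon_N$. Therefore
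\begin{equation}\label{eq:estar}
 e_*\le C\lambda^{-1/(1-\alpha)}+C\bar\epsilon_N .
\end{equation}

\emph{Step 3: removal of the drift.}
It\^o's formula and the backward equation give
\[
 \E u(0,x(0))=\E\int_0^T\chi(t)F(y(t))\dd t-\lambda\,\E\int_0^T(x(t)-y(t))\cdot\nabla u(t,y(t))\dd t .
\]
By \eqref{eq:lip}, the last term is at most $\lambda TGe_*^{1/2}$ in absolute value. Replacing $F(y(t))$ by $F(x(t))$ costs at most $Ce_*^{1/2}$. Proposition~\ref{prop:grad} and \eqref{eq:estar} now yield
\[
 \limsup_{N\to\infty}\Bigl|\int_0^T\chi(t)\,\E\pi_t^{\otimes m}(F)\dd t-\E\pi_0^{\otimes N}\bigl(u^N(0,\cdot)\bigr)\Bigr|
 \le C\lambda^{-(2\alpha-1)/(2-2\alpha)} .
\]
Let $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
The limit in Proposition~\ref{prop:stab} depends on $\pi$ only through its initial distribution. Since $T,\chi,m,F$ are arbitrary and the paths are continuous, all moment measures of $\pi_t$ are determined for every $t$. Hence so is the law of $\pi_t$. This applies to every initial distribution and to every time shift of the coefficients. The usual conditioning argument \cite[Theorem~4.4.2]{EK} then gives uniqueness in law for the Fleming--Viot problem. Proposition~\ref{prop:reduce} gives uniqueness for \eqref{eq:mp1}--\eqref{eq:mp2}. Existence is Lemma~\ref{lem:compact}.
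\end{proof}

\section{Small-scale statistics and nonuniqueness}\label{sec:non}

In this section $a=I$, $b=0$, $d\ge2$, and $X_0$ is a probability measure with density in $C_c^\infty$. The process $X$ is any solution for any continuous branching rate with values in $[1/2,2]$. We write $g_s(x)=\gamma(X_s,x)$ and $Z_s=X_s(1)$. \emph{All constants are independent of the rate and of the solution.} We may therefore choose the rate after the constants have been fixed.

We use the martingale measure $M(\mathrm ds,\mathrm dx)$ and time-dependent test functions as in \cite[Section~II.5]{P02}. We also use the following inequality for continuous local martingales starting at zero:
\begin{equation}\label{eq:exp}
 \Prob\Bigl(\sup_{s\le t}|L_s|\ge y,\ \langle L\rangle_t\le v\Bigr)\le2\mathrm e^{-y^2/(2v)}.
\end{equation}
An event depending on $R\ge2$ is \emph{negligible} if its probability is at most $C\exp(-R^c)$ for some $c>0$. An \emph{$R$-cube} is a set $z+[0,1/R)^d$ with $z\in R^{-1}\mathbb Z^d$. If $\nu(Q)\le v$ for all $R$-cubes $Q$, then
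\begin{equation}\label{eq:conv}
 \sup_x\int(1+R|x-y|)^{-d-1}\,\nu(\mathrm dy)\le Cv .
\end{equation}
Throughout, $R_k=2^k$.

\begin{lemma}[Local masses]\label{lem:mass}
Let $0<T\le1$ and $\ell=R^{-d}+\int_0^T(1+R^2s)^{-1}\dd s$. For $y\ge1$,
\[
 \Prob\bigl(X_s(Q)>y\ell\text{ for some $s\le T$ and some $R$-cube }Q\bigr)\le CR^{d+2}\mathrm e^{-cy}.
\]
\end{lemma}

\begin{proof}
Fix $t\le T$ and $z\in R^{-1}\mathbb Z^d$. Let $p$ be the Brownian transition density, and put
\[
 \phi_s=R^{-d}p_{R^{-2}+t-s}(\cdot-z),\qquad V_s=X_s(\phi_s),\qquad s\le t .
\]
Since $d\ge2$, we have $\phi_s\le q_s:=(1+R^2(t-s))^{-1}$. So $V$ is a nonnegative local martingale with $\mathrm d\langle V\rangle_s\le2q_sV_s\dd s$. The function $\vartheta_s=(\ell+\int_0^sq_r\dd r)^{-1}$ satisfies $\vartheta'=-q\vartheta^2$ and $\vartheta\ge1/(2\ell)$. Hence $\mathrm e^{\vartheta_sV_s}-1$ is a nonnegative supermartingale. Since $V_0\le CR^{-d}\le C\ell$, for each fixed $c'>0$ we obtain
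\[
 \Prob\Bigl(\sup_{s\le t}V_s\ge c'y\ell\Bigr)\le C\,\frac{V_0}{\ell}\,\mathrm e^{-c'y/2}.
\]
For $t-R^{-2}\le s\le t$, the function $\phi_s$ is bounded below by a constant $c'>0$ on the $R$-cube at $z$. The sum of $V_0$ over $z$ is bounded, and $1/\ell\le R^d$. Sum over $z$ and over $t\in\{T\}\cup(R^{-2}\mathbb N\cap[0,T])$.
\end{proof}

Both counterexamples have the same form. Given sets $\cK_k\subset\cM$ and numbers $\eta_k\downarrow0$, $k\ge k_0$, with $\eta_{k_0}\le\delta$, define
\begin{equation}\label{eq:theta}
 \theta(\nu)=\sup_{k\ge k_0}\bigl(\eta_k-\rho(\nu,\cK_k)^\alpha\bigr)^+ .
\end{equation}
Then $0\le\theta\le\delta$, $\theta\ge\eta_k$ on $\cK_k$, and $|\theta(\mu)-\theta(\nu)|\le\rho(\mu,\nu)^\alpha$. Let $\theta_K^-$ be the same supremum restricted to $k\le K$, and let $\theta_K^+=\max(\theta,\eta_K)$.

\begin{lemma}[Two limiting laws]\label{lem:two}
Let $\psi\in C_b^\infty$ with $|\psi|\le1$. Suppose there are $T,c>0$ such that, for all large $K$, the following hold with probability at least $3/4$.
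\begin{enumerate}
\item[(a)] For a solution with rate $1+\theta_K^-\psi$: whenever $t\le T$ and $\theta_K^-(X_s)=0$ for all $s<t$, one has $\rho(X_t,\cK_k)^\alpha\ge2\eta_k$ for $k_0\le k\le K$.
\item[(b)] For a solution with rate $1+\theta_K^+\psi$: one has $\int_0^T\theta(X_t)\dd t\ge c$.
\end{enumerate}
Then uniqueness in law fails for the rate $1+\theta\psi$.
\end{lemma}

\begin{proof}
On the event in (a), let $t_*=\inf\{t:\theta_K^-(X_t)>0\}$. If $t_*<T$, the finitely many inequalities in (a) hold at $t_*$. By path continuity, $\theta_K^-(X_t)$ then vanishes slightly beyond $t_*$, a contradiction. So $t_*\ge T$ and $\int_0^T\theta(X_t)\dd t\le T\eta_{K+1}$.

Both $\theta_K^\pm$ converge uniformly to $\theta$. By Lemma~\ref{lem:compact}, the two sequences of laws have limit points $P^\pm$, and these solve the problem with rate $1+\theta\psi$. The functional $J=\int_0^T\theta(X_t)\dd t$ is continuous. The portmanteau theorem gives $P^-(J=0)\ge3/4$ and $P^+(J\ge c)\ge3/4$. Hence $P^-\ne P^+$.
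\end{proof}

For Theorem~\ref{thm:half}, we construct a statistic that reads the recent branching rate from the power spectrum of the population. Choose an even function $w\ge0$ in $C_c^\infty(\{1<|\xi|<2\})$ with $\int w(\xi)|\xi|^{-2}\dd\xi=1$. Put
\[
 \kappa_s(x)=\int w(\xi)\mathrm e^{-s|\xi|^2}\cos(\xi\cdot x)\dd\xi,\qquad \mathfrak m(s)=\kappa_s(0).
\]
Then $\mathfrak m\ge0$, $\int_0^\infty\mathfrak m=1$, and
\begin{equation}\label{eq:kappa}
 |\kappa_s(x)|+|\nabla\kappa_s(x)|\le C\mathrm e^{-s/2}(1+|x|)^{-d-1}.
\end{equation}
Writing $\hat\nu$ for the Fourier transform, define
\[
 S_R(\nu)=\iint R^2\kappa_0(R(x-y))\,\nu(\mathrm dx)\nu(\mathrm dy)=R^2\int w(\xi)|\hat\nu(R\xi)|^2\dd\xi .
\]
Fix $\eps\in(0,1/4)$. Let $\cV_R$ be the set of $\nu\in\cM$ with $1/2\le\nu(1)\le2$ and $\nu(Q)\le R^{-2+\eps}$ for all $R$-cubes $Q$. For $\nu,\nu'\in\cV_R$, the difference $S_R(\nu)-S_R(\nu')$ is the integral of $R^2\kappa_0(R\,\cdot)*(\nu+\nu')$ against $\nu-\nu'$. By \eqref{eq:conv} and \eqref{eq:kappa},
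\begin{equation}\label{eq:Slip}
 |S_R(\nu)-S_R(\nu')|\le CR^{1+\eps}\rho(\nu,\nu').
\end{equation}
Let $T=1/64$ and $\Omega_0=\{1/2\le Z_t\le2\text{ for all }t\le T\}$. Since $\E\langle Z\rangle_T\le2T$, Doob's inequality gives $\Prob(\Omega_0)\ge7/8$.

\begin{lemma}[Reading the branching rate]\label{lem:read}
Suppose that $g_s$ does not depend on the location, and put $\bar g_R(t)=\int_0^tR^2\mathfrak m(R^2(t-s))g_s\dd s$. On $\Omega_0$, outside a negligible event, for all $t\le T$,
\[
 X_t\in\cV_R,\qquad |S_R(X_t)-Z_t\,\bar g_R(t)|\le CR^{-1+2\eps}.
\]
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:mass}, since $\ell\le CR^{-2}\log R$. We work on the event where it holds.

For each frequency $\xi$, the process $|\hat X_s(\xi)|^2$ has drift $-|\xi|^2|\hat X_s(\xi)|^2+g_sZ_s$. Variation of constants and the stochastic Fubini theorem give, for fixed $t$,
\begin{align*}
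 S_R(X_t)={}&R^2\int w(\xi)\mathrm e^{-tR^2|\xi|^2}|\hat X_0(R\xi)|^2\dd\xi
 +\int_0^tR^2\mathfrak m(R^2(t-s))g_sZ_s\dd s\\
 &+2\int_0^t\!\!\int\bigl(R^2\kappa_{R^2(t-s)}(R\,\cdot)*X_s\bigr)(x)\,M(\mathrm ds,\mathrm dx).
\end{align*}
The first term is $O(R^{-1})$, because $X_0$ has a smooth density of compact support. By \eqref{eq:conv} and \eqref{eq:kappa}, the stochastic integrand is bounded by $CR^\eps\mathrm e^{-R^2(t-s)/2}$, so the bracket is at most $CR^{-2+2\eps}$. By \eqref{eq:exp}, the last term is at most $R^{-1+2\eps}$ in absolute value outside a negligible event.

Apply \eqref{eq:exp} to $Z$ on consecutive intervals of length $R^{-2+\eps}$. Outside a negligible event, $|Z_t-Z_s|\le CR^{-1+2\eps}$ whenever $|t-s|\le R^{-2+\eps}$. The part of the middle term with $t-s>R^{-2+\eps}$ is $O(\mathrm e^{-R^\eps/2})$. So we may replace $Z_s$ by $Z_t$ in that term. A union bound proves the estimate for all $t\in R^{-8}\mathbb Z\cap[0,T]$.

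While $Z\le2$, the semimartingale $S_R(X_t)$ has drift and bracket density bounded by $CR^4$. By \eqref{eq:exp}, its oscillation on each grid interval is $O(R^{-1})$ outside a negligible event. The function $\bar g_R$ is bounded and has Lipschitz constant at most $CR^2$. The estimate therefore extends to all $t\le T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Choose $\eps$ so that $2\alpha(1-\eps)<1-3\eps$. In \eqref{eq:theta}, take
\[
 \eta_k=R_k^{-1+3\eps},\qquad
 \cK_k=\bigl\{\nu\in\cV_{R_k}:\ S_{R_k}(\nu)\ge(1+\eta_k/4)\,\nu(1)\bigr\}.
\]
The index $k_0$ will be increased finitely many times. For large $k_0$, with probability at least $3/4$, the event $\Omega_0$ occurs and the conclusions of Lemma~\ref{lem:read} hold for every $R=R_k$, $k\ge k_0$. We work on this event and verify Lemma~\ref{lem:two} with $\psi=1$. Note that $R_k^{-1+2\eps}=o(\eta_k)$.

\emph{Condition (a).}
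If $g=1$ on $[0,t)$, then $\bar g_{R_k}(t)\le1$, and hence $S_{R_k}(X_t)-Z_t\le\eta_k/16$. Every $\nu\in\cK_k$ satisfies $S_{R_k}(\nu)-\nu(1)\ge\eta_k/8$. By \eqref{eq:Slip},
\[
 \rho(X_t,\cK_k)\ge c\,\eta_kR_k^{-1-\eps}=cR_k^{-2+2\eps}.
\]
By the choice of $\eps$, the $\alpha$th power of the right side exceeds $2\eta_k$ for all $k\ge k_0$, once $k_0$ is large.

\emph{Condition (b).}
Let $g_s=1+\theta_K^+(X_s)$ with $K>k_0$. Put $s_K=0$ and $s_k=s_{k+1}+R_k^{-2+\eps}$ for $k_0\le k<K$. For large $k_0$ we have $s_{k_0}\le T/2$. We claim that $g\ge1+\eta_k$ on $[s_k,T]$.

This holds for $k=K$. Suppose it holds for $k+1$, and let $t\in[s_k,T]$. Since $\eta_{k+1}\ge\eta_k/2$,
\[
 \bar g_{R_k}(t)\ge(1+\eta_k/2)\bigl(1-C\mathrm e^{-R_k^\eps/2}\bigr).
\]
Lemma~\ref{lem:read} then gives $S_{R_k}(X_t)\ge(1+\eta_k/4)Z_t$. So $X_t\in\cK_k$ and $\theta(X_t)\ge\eta_k$, which completes the induction. At $k=k_0$ we obtain $\int_0^T\theta(X_t)\dd t\ge\eta_{k_0}T/2$.
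\end{proof}

A location-dependent rate can exploit a stronger effect near time zero. When $d\ge3$, the families alive at a small time $t$ are separated by distances of order $t^{1/d}$, much larger than their diameters. We compare the clustering in different regions at that scale.

Let $d\ge3$. Choose $\psi\in C_c^\infty$ with $|\psi|\le1$, $X_0(\psi)=0$ and $c_*:=X_0(\psi^2)/2>0$. Choose a signed even function $w\in C_c^\infty(\{1<|\xi|<2\})$ with $\int w=1$ and $\int|\xi|^2w=0$. Then $\kappa(x)=\int w(\xi)\cos(\xi\cdot x)\dd\xi$ satisfies $\kappa(0)=1$ and $\Delta\kappa(0)=0$. For $f\in\{1,\psi\}$, put
\[
 S_j^f(\nu)=\iint\kappa(R_j(x-y))f(x)\,\nu(\mathrm dx)\nu(\mathrm dy),\qquad
 t_j=R_j^{-d},\qquad \delta_j=R_j^{-3d/2+2\eps}.
\]
Let $\cW_j$ be the set of $\nu\in\cM$ with $\nu(1)\le2$ and $\nu(Q)\le R_j^{-d+\eps}$ for all $R_j$-cubes $Q$. As for \eqref{eq:Slip},
\begin{equation}\label{eq:Slip2}
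 |S_j^f(\nu)-S_j^f(\nu')|\le CR_j^{1-d+\eps}\rho(\nu,\nu'),\qquad\nu,\nu'\in\cW_j .
\end{equation}

\begin{lemma}[A clock and a signal]\label{lem:clock}
Suppose that $g_s=1+\theta_s\psi$ with $0\le\theta_s\le1/2$. Outside an event that is negligible in $R_j$, for all $t\le t_j$ one has $X_t\in\cW_j$, $X_t(\psi^2)\ge c_*$, and
\[
 |S_j^1(X_t)-t|\le C\delta_j,\qquad
 \Bigl|S_j^\psi(X_t)-\int_0^t\theta_sX_s(\psi^2)\dd s\Bigr|\le C\delta_j .
\]
\end{lemma}

\begin{proof}
Write $R=R_j$, which we may assume large. Stop when $Z$ reaches $2$, and apply \eqref{eq:exp}. Outside a negligible event,
\begin{equation}\label{eq:lin}
 |X_t(f)-X_0(f)|\le R^{-d/2+\eps},\qquad t\le t_j,\quad f\in\{1,\psi,\psi^2\}.
\end{equation}
Lemma~\ref{lem:mass} with $T=t_j$ has $\ell\le2R^{-d}$. Thus $X_t\in\cW_j$ for all $t\le t_j$ outside a negligible event.

Fix $f\in\{1,\psi\}$. For a kernel $\varkappa$ among $\kappa,\Delta\kappa,\Delta^2\kappa$, let $U^\varkappa_t$ denote $S_j^f(X_t)$ with $\kappa$ replaced by $\varkappa$. By \eqref{eq:conv}, $|U_t^\varkappa|\le CR^{-d+\eps}$. The Fourier transform of $\varkappa$ vanishes near zero and $X_0$ is smooth, so $U_0^\varkappa=O(\delta_j)$.

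Apply It\^o's formula to $U^\varkappa$. This is legitimate because the Fourier representation of $\varkappa$ expresses the kernel as a superposition of products of smooth bounded functions. The drift terms containing a derivative of $f$ have time integral $O(t_jR^{1-d+\eps})=O(\delta_j)$. The martingale integrand is $O(R^{-d+\eps})$, so its bracket is $O(R^{-3d+2\eps})$. By \eqref{eq:exp}, outside a negligible event,
\begin{equation}\label{eq:U}
 U_t^\varkappa=\varkappa(0)\int_0^tX_s(g_sf)\dd s+R^2\int_0^tU_s^{\Delta\varkappa}\dd s+O(\delta_j),\qquad t\le t_j,
\end{equation}
for $\varkappa=\kappa$ and $\varkappa=\Delta\kappa$.

Since $\Delta\kappa(0)=0$, the second case gives $|U_t^{\Delta\kappa}|\le CR^{2-2d+\eps}+C\delta_j$. Hence, for $\varkappa=\kappa$, the second integral term in \eqref{eq:U} is at most $CR^{4-3d+\eps}+CR^{2-d}\delta_j$. This is $O(\delta_j)$ because $d\ge3$. Finally, \eqref{eq:lin} gives
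\[
 X_s(g_s)=1+O(R^{-d/2+\eps}),\qquad X_s(g_s\psi)=\theta_sX_s(\psi^2)+O(R^{-d/2+\eps}).
\]
Substitute these into \eqref{eq:U}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose $\eps\in(0,1/4)$ so that $\alpha(d/2+1-2\eps)<d/2-3\eps$, and put $\eta_k=R_k^{-d/2+3\eps}$. Then $\delta_{k-1}=o(\eta_kt_k)$ and $\delta_j=o(t_j)$. Let $\cK_{k_0}=\emptyset$. For $k>k_0$, let $\cK_k$ consist of all $\nu$ such that
\[
 \nu\in\cW_j\ \text{ and }\ S_j^1(\nu)\le t_k+\tfrac14t_{j+1}\quad(k_0\le j<k),
 \qquad S_{k-1}^\psi(\nu)\ge c_*2^{-2d-2}\eta_kt_k .
\]
For large $k_0$, the conclusions of Lemma~\ref{lem:clock} hold for all $j\ge k_0$ with probability at least $3/4$. We work on this event and verify Lemma~\ref{lem:two} with $T=t_{k_0}$, increasing $k_0$ when necessary.

\emph{Condition (a).}
Suppose that $\theta_s=0$ for $s<t\le T$, and let $\nu\in\cK_k$. If $t\le t_{k-1}$, then $|S_{k-1}^\psi(X_t)|\le C\delta_{k-1}$. By \eqref{eq:Slip2}, $\rho(X_t,\nu)\ge c\,\eta_kR_k^{-1-\eps}$.

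Otherwise $t\in(t_{j+1},t_j]$ for some $j$ with $k_0\le j\le k-2$. In this case
\[
 S_j^1(X_t)\ge t_{j+1}-C\delta_j,\qquad S_j^1(\nu)\le t_{j+2}+\tfrac14t_{j+1}\le\tfrac38t_{j+1},
\]
and \eqref{eq:Slip2} gives $\rho(X_t,\nu)\ge cR_j^{-1-\eps}\ge cR_k^{-1-\eps}$.

In both cases $\rho(X_t,\cK_k)\ge cR_k^{-d/2-1+2\eps}$. By the choice of $\eps$, the $\alpha$th power of this bound exceeds $2\eta_k$ for large $k_0$.

\emph{Condition (b).}
Let $\theta_s=\theta_K^+(X_s)$ with $K>k_0+1$. We claim that $\theta_s\ge\eta_k$ on $[t_{k+1},t_k]$ for $k_0<k\le K$. This holds for $k=K$. Suppose it holds for $k+1$, and let $t\in[t_{k+1},t_k]$. Lemma~\ref{lem:clock} gives
\[
 S_{k-1}^\psi(X_t)\ge c_*\eta_{k+1}(t_{k+1}-t_{k+2})-C\delta_{k-1}\ge c_*2^{-2d-2}\eta_kt_k .
\]
For $k_0\le j<k$, the same lemma gives $X_t\in\cW_j$ and $S_j^1(X_t)\le t_k+C\delta_j\le t_k+t_{j+1}/4$. Thus $X_t\in\cK_k$ and $\theta(X_t)\ge\eta_k$, which completes the induction. At $k=k_0+1$ we obtain
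\[
 \int_0^T\theta(X_t)\dd t\ge\eta_{k_0+1}(t_{k_0+1}-t_{k_0+2})>0,
\]
and this bound does not depend on $K$.
\end{proof}

\appendix

\section{Existence and compactness}

The following facts are standard; compare \cite{MR}. We recall the argument.

\begin{lemma}\label{lem:compact}
Under Assumption~\ref{ass}, for any $\alpha\in(0,1]$, a solution exists from every $X_0\in\cM$. Suppose that $(a,b,\gamma_K)$ satisfy the assumption with common constants and that $\gamma_K\to\gamma$ uniformly. Then any sequence of corresponding solutions from $X_0$ is tight, and every limit point solves the problem for $(a,b,\gamma)$.
\end{lemma}

\begin{proof}
Consider all continuous processes from $X_0$ that satisfy \eqref{eq:mp1}--\eqref{eq:mp2} with the coefficients replaced by predictable fields bounded by $C_0$. The total mass satisfies $\mathrm d\langle Z\rangle_t\le C_0Z_t\dd t$, so $\sup_{t\le T}Z_t$ has uniformly bounded moments of every order. The Burkholder--Davis--Gundy inequality gives $\E|X_t(\phi)-X_s(\phi)|^4\le C_{\phi,T}|t-s|^2$ for $\phi\in C_b^2$ and $s,t\le T$.

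Let $0\le\phi\le1$ be smooth, equal to zero on $\{|x|\le1\}$ and to one on $\{|x|\ge2\}$. For $R\ge1$, put $\phi_R=\phi(\cdot/R)$. Then $X_t(\phi_R)$ is bounded above by the nonnegative submartingale
\[
 X_0(\phi_R)+CR^{-1}\int_0^tZ_s\dd s+M_t(\phi_R),
\]
whose mean tends to zero as $R\to\infty$. This gives compact containment, and Jakubowski's criterion \cite[Theorem~II.4.1]{P02} gives tightness of the whole family.

For continuous coefficients, the processes in \eqref{eq:mp1}--\eqref{eq:mp2} are continuous functionals of the path. The moment bounds allow the martingale identities to pass to weak limits. This proves the second assertion. For existence, freeze the measure argument of the coefficients at the start of each time step of length $1/n$. On each step the process is an ordinary superprocess. These approximations belong to the tight family above. The freezing error vanishes along uniformly convergent paths, so every limit point is a solution.
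\end{proof}

\end{document}
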